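\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}

\title[Local control systems and classical groups]{Local control systems and the classical diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

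\begin{abstract}
We prove an exact Rashevskii--Chow theorem for groups of diffeomorphisms. Consider the time-dependent vector fields on a closed manifold that lie in the image of a given linear differential operator. If their flows can move any point to any other point, then their time-one maps form exactly one of the four classical groups: the identity component of the diffeomorphism group, a group of exact volume-preserving maps, a Hamiltonian group or a contact group. The volume or symplectic form may be twisted by a flat line bundle. In particular, every volume-preserving diffeomorphism isotopic to the identity is produced by an incompressible flow tangent to any prescribed bracket-generating subbundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $D$ be a bracket-generating subbundle of the tangent bundle of a closed connected manifold $M$. By the theorem of Rashevskii and Chow \cite{Ras38,Cho39}, a point can be steered to any other point with velocity in $D$. One can also try to steer all points at once. Khesin and Lee \cite{KhLe09} showed that flows tangent to $D$ carry a volume form to any other one with the same integral. Agrachev and Caponigro \cite{AgCa09} showed that such flows produce every diffeomorphism isotopic to the identity, see also \cite{ArTr17}. If $M$ is filled with an incompressible fluid, the corresponding question is whether divergence-free flows tangent to $D$ produce every volume-preserving diffeomorphism isotopic to the identity. To our knowledge this has remained open.

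The question is an instance of a general problem, that of finding an exact Rashevskii--Chow theorem in infinite dimensions. The general results give only density of the reachable set, see e.g.\ \cite{KhMa14}. Exact controllability is known for some distributions on the diffeomorphism group of the circle \cite{GMV15}. The results of \cite{AgCa09,ArTr17} hold on all closed manifolds, but they need the admissible vector fields to form a $C^\infty(M)$-module. This fails as soon as the fields are required to preserve a volume form, a symplectic form or a contact structure.

We solve the problem when the admissible vector fields are the values of linear differential operators, of any order. We call such systems \emph{local}. Our main result, Theorem~\ref{th:main}, says that if a local system can steer single points, then its reachable set is \emph{equal} to one of the four classical groups of diffeomorphisms. No closure is taken, and there is no assumption of analyticity, constant rank or ellipticity. The controls are allowed to depend on time, and we do not claim that finitely many autonomous flows suffice, as they do in \cite{AgCa09}.

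A positive answer to the question on incompressible flows follows. So does the statement that a group of diffeomorphisms containing a classical group either preserves the corresponding structure or contains a larger classical group. The symplectic case of the latter is Gromov's maximality theorem \cite[Section~3.4.4]{Gro86}.

The four groups come from Cartan's list of primitive infinite Lie algebras \cite{Car09}. To pass from formal to exact statements, we invert an underdetermined linear operator by a differential operator and apply the Nash--Moser theorem. This strategy is due to Gromov \cite[Sections~2.3.8 and~3.4.4]{Gro86}, and in control theory it appears together with Coron's return method \cite{Cor92,CoLi14}. In general such inverses do not survive perturbations. Here they do, because all the operators that occur are sections of one fixed vector bundle, which is invariant under the reachable group.

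In Section~\ref{sec:def} we define local systems and state the theorem. We find the invariant structure in Section~\ref{sec:structure}, study the adjoint equations in Section~\ref{sec:adjoint} and finish the proof in Section~\ref{sec:exact}. Section~\ref{sec:applications} contains the two applications, and Section~\ref{sec:examples} gives examples.

\subsection{Notation and conventions}
All objects are $C^\infty$, and $M$ is a closed connected manifold of dimension $n\geq1$. By an \emph{operator} we mean a linear differential operator. The sections of a vector bundle $F$ are denoted by $\Gamma(F)$, and $F^\dagger$ is the tensor product of $F^*$ with the bundle of densities. An operator $T\colon\Gamma(E)\to\Gamma(F)$ has the transpose $T^\dagger\colon\Gamma(F^\dagger)\to\Gamma(E^\dagger)$. We write $\cL_X$ for the Lie derivative. A \emph{formal} section at $x$ is a Taylor series at $x$, and spaces of formal sections carry the adic topology.

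\section{Local control systems}
\subsection{Definition of the reachable group}\label{sec:def}

\begin{definition}
A \emph{local control system} on $M$ is a family $\cC$ of operators $L\colon C^\infty(M,\R^{r_L})\to\Gamma(TM)$. Its \emph{reachable group} $G\subseteq\Diff(M)$ is generated by the time-one maps of the time-dependent vector fields $Lu_t$, where $L\in\cC$ and $u\in C^\infty([0,1]\times M,\R^{r_L})$.
\end{definition}

Every vector bundle is a quotient of a trivial one, so the controls may also be sections of vector bundles. If $\cC$ consists of a single operator, then reversal and concatenation of controls show that every element of $G$ is itself such a time-one map.

Let $\Lambda$ be a flat real line bundle. Forms with values in $\Lambda$ are differentiated in flat local trivializations. The \emph{classical structures} and their Lie algebras $\fg$ are the following.
\begin{enumerate}
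\item[(W)] There is no structure, and $\fg=\Gamma(TM)$.
\item[(S)] We have $n\geq3$ and a nowhere vanishing $\Lambda$-valued $n$-form $\mu$. Then $\fg$ consists of the fields $X$ such that $\iota_X\mu$ is exact.
\item[(H)] We have $n=2m$ and a closed nondegenerate $\Lambda$-valued two-form $\omega$. Then $\fg$ consists of the fields $X_h$ defined by $\iota_{X_h}\omega=dh$, with $h\in\Gamma(\Lambda)$.
\item[(K)] We have $n=2m+1\geq3$ and a contact structure $\xi\subset TM$. Then $\fg$ consists of the fields preserving $\xi$.
\end{enumerate}
The \emph{classical group} $\cG$ is the group of time-one maps of time-dependent vector fields in $\fg$. In case (W) it is the identity component $\Diff_0(M)$. In cases (S) and (H), an element of $\cG$ acts on $\Lambda$ by its unique flat lift that preserves the form. We identify two forms that differ by an isomorphism of flat line bundles, for instance by a constant factor.

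\begin{theorem}\label{th:main}
Let $\cC$ be a local control system whose reachable group $G$ is transitive on $M$. Then there is a classical structure on $M$ such that every $L\in\cC$ takes values in $\fg$, and $G=\cG$.
\end{theorem}

By the Rashevskii--Chow theorem, the hypothesis holds whenever the fields $Lu$ and their iterated brackets span $TM$. The next remark helps to decide which case occurs.

\begin{remark}\label{re:unique}
Consider the linear parts at $x$ of the fields in $\fg$ that vanish at $x$. They form $\mathfrak{gl}(n)$, $\mathfrak{sl}(n)$ and $\mathfrak{sp}(2m)$ in the first three cases. In case (K), one of them has nonzero trace and their only invariant hyperplane is $\xi_x$. A $\fg$-invariant structure is determined by its value at one point. Hence the only structures of type (S), (H) or (K) that $\fg$ preserves are its own one and, in case (H), the form $\omega^m$.
\end{remark}

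For the rest of this section we assume that $G$ is transitive.

\subsection{The invariant structure}\label{sec:structure}
Let $\cX$ be the set of vector fields $g_*Lu$ with $g\in G$, $L\in\cC$ and $u$ arbitrary. It is $G$-invariant, and the flow of each of its elements lies in $G$. Fix $x\in M$ and let $\fl$ be the closed span of the Taylor series at $x$ of the elements of $\cX$.

For $Y,Y'\in\cX$, the bracket $[Y,Y']$ is the derivative at $t=0$ of the curve $\exp(tY)^*Y'$ in $\cX$. Hence each of its finite jets is a linear combination of jets of elements of $\cX$. It follows that $\fl$ is a Lie algebra. It also follows that the distribution spanned by $\cX$, which has constant rank by transitivity, is integrable. The orbits of $G$ lie in its leaves, so $\cX$ spans $TM$.

We use the following form of Cartan's classification. The real case is proved in \cite{MoTa70,Shn70}, see also \cite{Car09,SiSt65}, and see \cite{GuSt64} for the realization by formal vector fields.

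\begin{theorem}\label{th:Cartan}
Let $\fl$ be a closed, transitive, infinite-dimensional Lie algebra of formal vector fields on $\R^n$. Assume that the subalgebra $\fl_0$ of fields vanishing at the origin is maximal. Then, in suitable formal coordinates, one of the following holds.
\begin{enumerate}[\rm (a)]
\item $\fl$ is the algebra of all formal fields, or of all those preserving the standard volume form, symplectic form or contact structure.
\item $\fl$ is the algebra of all formal fields preserving the standard volume form or symplectic form up to a constant factor.
\item $n$ is even and $\fl$ consists of formal holomorphic fields on $\mathbb{C}^{n/2}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:structure}
There is a classical structure such that every $L\in\cC$ takes values in $\fg$, and $\fl$ consists of all formal fields at $x$ that preserve this structure.
\end{proposition}

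\begin{proof}
Let $\fh$ be the algebra of linear parts of the elements of $\fl_0$. Lift the fields of $\cX$ to the universal cover $\widetilde M$, and then to its frame bundle. We identify $x$ with one of its lifts. Let $\mathcal{O}$ be the orbit of a frame at $x$ under the lifted flows.

The family $\cX$ is invariant under its own flows. By the orbit theorem \cite{Sus73}, $\mathcal{O}$ is therefore a connected immersed submanifold whose tangent spaces are spanned by the lifted fields. The lifted flows commute with $\mathrm{GL}(n)$, so $\mathcal{O}\to\widetilde M$ is a principal bundle whose group has Lie algebra $\fh$. This group is connected because $\widetilde M$ is simply connected. We obtain the following.
\begin{enumerate}
\item[$(*)$] Every $\fh$-invariant subspace of $T_xM$, and every $\fh$-invariant tensor at $x$, extends uniquely to a smooth $\cX$-invariant field on $\widetilde M$.
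\end{enumerate}

We show that $\fl_0$ is maximal. Let $\mathfrak{k}$ be a subalgebra with $\fl_0\subsetneq\mathfrak{k}\subseteq\fl$. Its values at $x$ form a nonzero $\fh$-invariant subspace, which extends to an invariant subbundle $E\subseteq T\widetilde M$. Given sections $Z_1,Z_2$ of $E$, choose $Y_1,Y_2\in\mathfrak{k}$ with the same values at $x$. Then $[Y_1-Z_1,Y_2-Z_2]$ vanishes at $x$, so
\[
[Z_1,Z_2]|_x=\big([Y_1,Z_2]+[Z_1,Y_2]-[Y_1,Y_2]\big)|_x\in E_x.
\]
By invariance, $E$ is integrable everywhere.

Now let $y\in\widetilde M$ and $Y=g_*Lu\in\cX$. By cutting off $u$, without changing the lift of $Y$ near $y$, we can arrange that this lift restricts to a compactly supported field in a small foliation chart around $y$. It preserves the foliation, so its transverse components are constant along plaques. They therefore vanish, and $Y|_y\in E_y$. Since $\cX$ spans the tangent bundle, we get $E=T\widetilde M$ and $\mathfrak{k}=\fl$.

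By transitivity, there is an operator $T=g_*L$, of order $r$ say, whose principal symbol at $x$ is nonzero. Use coordinates centered at $x$. For a suitable linear function $\ell$ and a constant vector $e$, and for all $N>r$, the lowest order term of $T(\ell^Ne)$ is a nonzero multiple of $\ell^{N-r}w$, where $w\neq0$ is a fixed vector. Thus $\fl$ is infinite-dimensional and Theorem~\ref{th:Cartan} applies. Case (c) is impossible, since a nonconstant holomorphic polynomial map cannot take its values in a real line.

In case (b), every element of $\fl$ has constant formal divergence. For each $T=g_*L$, the formal operator $\dv\circ\, T$ then annihilates $x_1^Nu$ for all $u$, when $N$ is large. Its principal symbol multiplied by $x_1^N$ must vanish, so $\dv\circ\, T=0$. Hence every element of $\fl$ has divergence zero, which contradicts (b).

We are therefore in case (a). If $\fl$ contains all formal fields, we take (W). Otherwise, use $(*)$ to extend the value at $x$ of the invariant formal form or hyperplane field to an invariant field $\tau$ on $\widetilde M$. The Taylor series of $\tau$ is $\fl$-invariant. It agrees with the formal structure, because $\fl$ is transitive. Thus $\tau$ is a volume form, a symplectic form or a contact structure, first at $x$ and then everywhere by invariance. An area form is counted as symplectic.

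Deck transformations preserve the lifted fields. By the uniqueness in $(*)$, they preserve $\tau$ in the contact case and multiply it by constants in the other cases. These constants define $\Lambda$, and $\tau$ descends to a classical structure preserved by all the fields $Lu$.

It remains to check exactness in cases (S) and (H). A partition of unity applied to $u$ writes $Lu$ as a sum of fields $Lu_j$ supported in balls. The closed forms $\iota_{Lu_j}\mu$ and $\iota_{Lu_j}\omega$ have degree less than $n$, so they have primitives with compact support in these balls.
\end{proof}

We fix this structure from now on. We have $G\subseteq\cG$, and we must prove the opposite inclusion.

\subsection{Potentials and the adjoint equations}\label{sec:adjoint}
We parametrize $\fg$ by a surjective operator $P\colon\Gamma(F)\to\fg$, and we also choose an operator $K\colon\Gamma(F')\to\Gamma(F)$ with $PK=0$.
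\begin{enumerate}
\item[(W)] $F=TM$, $P=\id$ and $K=0$.
\item[(S)] $F=\bigwedge^{n-2}T^*M\otimes\Lambda$, $\iota_{P\beta}\mu=d\beta$ and $K=d$.
\item[(H)] $F=\bigwedge^{n-1}T^*M\otimes\Lambda^{m+1}$, $P\beta=X_h$ where $h\,\omega^m=d\beta$, and $K=d$.
\item[(K)] $F=TM/\xi$, $P\beta$ is the contact field that projects to $\beta$, and $K=0$.
\end{enumerate}
Surjectivity needs a comment in case (H). If $\lambda$ is the holonomy of $\Lambda$, then the orientation character of $M$ is $(\operatorname{sgn}\lambda)^m$. By Poincar\'e duality, $H^n(M,\Lambda^{m+1})=0$ unless $\Lambda$ is trivial. When $\Lambda$ is trivial, we may subtract from $h$ its mean.

The operators $P$ and $K$ commute with $\cG$. There is a linear map $Q\colon\Gamma(TM)\to\Gamma(F)$, tame in the sense of \cite{Ham82}, such that $PQ=\id$ on $\fg$. This is clear in cases (W) and (K), and in the other two cases we choose primitives by Hodge theory. In particular, $PQ$ is a tame projection onto $\fg$.

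\begin{lemma}\label{lem:lift}
There are $L\in\cC$ and operators $A\colon C^\infty(M)\to\Gamma(F)$ and $B\colon C^\inf(M)\to C^\infty(M,\R^{r_L})$ such that $PA=LB\neq0$.
\end{lemma}

\begin{proof}
Choose $L\neq0$, and let $B$ be multiplication by a section supported in a small coordinate ball, with $LB\neq0$. In cases (W) and (K), $Q$ is a bundle map and we take $A=QLB$.

For the other cases, let $T$ be an operator from functions to $p$-forms, with coefficients compactly supported in the ball, such that $dT=0$. Its principal symbol satisfies $\zeta\wedge\sigma(\zeta)=0$. If $T$ has positive order, exactness of the Koszul complex gives $\sigma=\zeta\wedge\sigma'$, where $\sigma'$ is polynomial in $\zeta$ and depends linearly on $\sigma$. Subtracting and iterating, we obtain $T=dT'+a$, where $a$ has order zero and $T'$ and $a$ are again supported in the ball. Moreover, $a=0$ if $p<n$.

This settles case (S). In case (H), two applications give an operator $h$ with $LBf=X_{h(f)}$ and $h(f)\,\omega^m=dT'f+fa$. If $a=0$, we take $A=T'$. Otherwise, choose a smaller ball on which $a$ has no zeros. The operator $h$ is nonzero there, because an operator $dT'$ cannot be nonzero and of order zero. Choose a bump function $\chi$ in this ball that is nonzero at a point where the principal symbol of the restriction of $h$ is nonzero. Define $B'$ by
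\[
(B'f)\,a=d(\chi f\,dx_2\wedge\dots\wedge dx_n).
\]
Then $h(B'f)\,\omega^m=dAf$ with $Af=T'B'f+\chi f\,dx_2\wedge\dots\wedge dx_n$. Multiplying principal symbols shows that $d\circ h\circ B'\neq0$. We replace $B$ by $BB'$.
\end{proof}

For $g\in G$, define the operator $A_g$ by $A_gf=g_*A(f\circ g)$. Then
\begin{equation}\label{eq:Ag}
PA_gf=g_*LB(f\circ g).
\end{equation}

\begin{proposition}\label{prop:formal}
Let $\alpha$ be a formal section of $F^\dagger$ at $x$. If $K^\dagger\alpha=0$ and $A_g^\dagger\alpha=0$ for all $g\in G$, then $\alpha=0$.
\end{proposition}

The proof rests on an irreducibility statement. Let $\mathcal{N}$ be the space of formal sections of $F^\dagger$ at $x$ annihilated by $K^\dagger$. In cases (S) and (H), it consists of the closed formal two-forms and one-forms, respectively.

\begin{lemma}\label{lem:irreducible}
The only nonzero closed $\fl$-invariant subspace of $\mathcal{N}$ is $\mathcal{N}$.
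\end{lemma}

\begin{proof}
Use coordinates in which the structure is standard, and give each coordinate weight one. The exception is case (K), where $\xi=\ker\theta$ with $\theta=dz-\sum p_i\,dq_i$, and $z$ has weight two. In that case $F^\dagger$ is trivialized by $c=\theta\otimes|\theta\wedge(d\theta)^m|$, and the real multiples of $c$ are called constant. By Proposition~\ref{prop:structure}, $\fl$ contains all polynomial fields that preserve the structure.

Let $\mathcal{S}\neq0$ be a closed invariant subspace, and let $\mathcal{S}'$ be the span of the lowest weight terms of its elements. Then $\mathcal{S}'$ is invariant under the polynomial fields in $\fl$. The fields of negative weight span the tangent space at every point and annihilate the constant sections. Applying them repeatedly, we find a nonzero constant section in $\mathcal{S}'$. The fields of weight zero act irreducibly on the constant sections, so $\mathcal{S}'$ contains all of them.

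For a polynomial $f$ we have, in the four cases,
\begin{align*}
\cL_{f\partial_i}(dx_j\otimes|dx|)&=(\partial_if)\,dx_j\otimes|dx| \qquad (i\neq j),\\
\cL_{(\partial_3f)\partial_1-(\partial_1f)\partial_3}(dx_1\wedge dx_2)&=d\big((\partial_3f)\,dx_2\big),\\
\cL_{X_f}\,dq_1&=\pm\, d(\partial f/\partial p_1),\\
\cL_{Pf}\,c&=(m+2)(\partial_zf)\,c.
\end{align*}
For $n=1$, the first formula holds with $i=j$ and an extra factor $2$. Every polynomial is a partial derivative in any chosen variable, and closed polynomial forms have polynomial primitives. Hence, permuting the coordinates in the second formula, we see that $\mathcal{S}'$ contains all polynomial elements of $\mathcal{N}$. Thus $\mathcal{S}$ is dense in $\mathcal{N}$, and it is closed by assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
The solutions form a closed subspace $\mathcal{S}\subseteq\mathcal{N}$. Let $\alpha\in\mathcal{S}$ and $Y\in\cX$. Differentiating the identity $A^\dagger_{\exp(tY)g}\alpha=0$ at $t=0$ gives
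\[
A_g^\dagger\cL_Y\alpha=\cL_YA_g^\dagger\alpha=0.
\]
Since $K^\dagger$ commutes with $\cL_Y$, the space $\mathcal{S}$ is invariant under $\cX$, and hence under $\fl$.

By transitivity and Lemma~\ref{lem:lift}, there is $g\in G$ such that $A_g^\dagger P^\dagger$ has a nonzero coefficient at $x$. The formal image of $P^\dagger$ lies in $\mathcal{N}$, so $\mathcal{S}\neq\mathcal{N}$. Lemma~\ref{lem:irreducible} now gives $\mathcal{S}=0$.
\end{proof}

\subsection{Exact controllability}\label{sec:exact}
Fix a positive density on $M$, and use it to identify densities with functions. An operator $T\colon C^\infty(M)\to\Gamma(F)$ of order at most $s$ defines at each $y\in M$ the linear functional $\alpha\mapsto(T^\dagger\alpha)(y)$ on $s$-jets. This identifies such operators with the sections of the vector bundle $(J^sF^\dagger)^*$. Multiplying the section $T$ by a function $c$ gives the operator $f\mapsto T(cf)$. The operators $f\mapsto f\beta$ of order zero are the sections of a subbundle, which we identify with $F$. The group $G$ acts on $(J^sF^\dagger)^*$ by bundle automorphisms, through conjugation of operators.

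Given $k$, choose $s\geq k+1+\operatorname{ord}A$. Let $R_y\subseteq(J^s_yF^\dagger)^*$ be the span of the values at $y$ of all the operators
\begin{equation}\label{eq:generators}
A_gS\quad\text{and}\quad KS',
\end{equation}
where $g\in G$, and where $S\colon C^\infty(M)\to C^\infty(M)$ and $S'\colon C^\infty(M)\to\Gamma(F')$ have order at most $k$.

\begin{lemma}\label{lem:bundle}
The spaces $R_y$ form a smooth vector bundle $R$. If $k$ is large enough, then $F\subseteq R$.
\end{lemma}

\begin{proof}
The family \eqref{eq:generators} is invariant under conjugation by $G$. Hence $\dim R_y$ is constant. Since $R$ is spanned by smooth sections, it is a smooth subbundle.

Let $V=\bigcup_s(J^s_xF^\dagger)^*$. Its full algebraic dual is the space of formal sections of $F^\dagger$ at $x$. By Proposition~\ref{prop:formal}, the increasing union over $k$ of the spaces $R_x$ has zero annihilator in this dual. The union is therefore all of $V$, and $F_x\subseteq R_x$ for large $k$. By $G$-invariance, the same inclusion holds at every point.
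\end{proof}

Fix such a $k$. By compactness, there are finitely many $g_i$, $S_a$ and $S'_b$ such that the sections $A_{g_i}S_a$ and $\kappa_b=KS'_b$ span $R$ everywhere. Choose nonzero smooth functions $\chi_i$ supported in disjoint closed subintervals of $(0,1)$. For $f\in C^\infty([0,1]\times M)$, let $\varphi_t$ be the flow of
\[
X_t=\sum_i\chi_i(t)\,PA_{g_i}f_t,\qquad\varphi_0=\id,
\]
and put $\Phi(f)=\varphi_1$. By \eqref{eq:Ag}, the flow on the $i$-th interval is the conjugate by $g_i$ of a flow of the control system. Thus $\varphi_t\in G$ for every $t$ and every $f$.

We recall the variation formula for the flow of a time-dependent vector field,
\begin{equation}\label{eq:variation}
(T\varphi_t)^{-1}\circ\delta\varphi_t=\int_0^t\varphi_\tau^*\,\delta X_\tau\,d\tau.
\end{equation}
It shows that the derivative of $\Phi$, translated to the identity, is
\begin{equation}\label{eq:linear}
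\Phi'(f)w=\int_0^1\sum_i\chi_i(t)\,PA_{\varphi_t^{-1}g_i}(w_t\circ\varphi_t)\,dt\ \in\ \fg.
\end{equation}

We use Hamilton's calculus of smooth tame maps \cite[Part~II]{Ham82}. Nonlinear differential operators, composition and inversion of diffeomorphisms, and integration in a parameter are smooth tame, also for families parametrized by compact intervals. So is the map $X\mapsto\varphi$. Indeed, it is inverse to the smooth tame map $\varphi\mapsto\partial_t\varphi\circ\varphi^{-1}$, whose derivative is inverted by \eqref{eq:variation}, so that \cite[Theorem~III.1.1.1]{Ham82} applies.

\begin{proposition}\label{prop:inverse}
For $f$ in a neighborhood of zero, there is a smooth tame family of linear maps $\Psi(f)\colon\fg\to C^\infty([0,1]\times M)$ with $\Phi'(f)\Psi(f)=\id$.
\end{proposition}

\begin{proof}
Define
\[
\sigma_a(t)=\sum_i\chi_i(t)\,A_{\varphi_t^{-1}g_i}S_a.
\]
Since $\varphi_t^{-1}g_i\in G$, these operators are sections of the same bundle $R$, whatever $f$ is. Choose an inner product on $R$ and consider the bundle endomorphism
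\[
\Theta_f=\sum_a\int_0^1\langle\sigma_a(t),\cdot\,\rangle\,\sigma_a(t)\,dt+\sum_b\langle\kappa_b,\cdot\,\rangle\,\kappa_b.
\]
It is positive definite for $f=0$, by the choice of $g_i$, $S_a$ and $S'_b$. It is therefore invertible for all $f$ near zero.

Given $\eta\in\fg$, Lemma~\ref{lem:bundle} allows us to regard $\beta=Q\eta$ as a section of $R$. Put
\[
c_a(t)=\langle\sigma_a(t),\Theta_f^{-1}\beta\rangle,\qquad c'_b=\langle\kappa_b,\Theta_f^{-1}\beta\rangle.
\]
Then $\beta=\sum_a\int_0^1c_a(t)\sigma_a(t)\,dt+\sum_bc'_b\kappa_b$ as sections of $R$. Read this as an identity between operators, and apply both sides to the constant function $1$. We get
\[
\beta=\int_0^1\sum_i\chi_i(t)\,A_{\varphi_t^{-1}g_i}\Big(\sum_aS_ac_a(t)\Big)\,dt+K\sum_bS'_bc'_b.
\]
Now apply $P$, using $P\beta=\eta$ and $PK=0$. Comparison with \eqref{eq:linear} shows that
\[
(\Psi(f)\eta)_t=\Big(\sum_aS_ac_a(t)\Big)\circ\varphi_t^{-1}
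\]
is a right inverse. It is built from $Q$, from pointwise inversion of matrices and from the operations listed above, so it is smooth tame in $(f,\eta)$.
\end{proof}

We need the Nash--Moser theorem in the following form \cite[Theorem~III.1.1.3]{Ham82}. Let a smooth tame map be given from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. If its derivatives have a smooth tame family of right inverses, then the map is locally surjective. We apply this to paths in $\fg$, so that no manifold structure on $\cG$ is needed.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal{V}$ be the space of smooth paths $s\mapsto f^s$ in $C^\infty([0,1]\times M)$, with $s\in[0,1]$ and $f^0=0$. Let $\mathcal{W}=C^\infty([0,1],\fg)$. Both spaces are tame, being tame direct summands of spaces of smooth sections. For $f\in\mathcal{V}$ near zero, put $\psi_s=\Phi(f^s)\in G$ and
\[
\mathcal{F}(f)_s=(T\psi_s)^{-1}\circ\partial_s\psi_s=\Phi'(f^s)\,\partial_sf^s.
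\]
This defines a smooth tame map into $\mathcal{W}$, with $\mathcal{F}(0)=0$.

The path $\psi_s^{-1}$ is the flow of $-\mathcal{F}(f)_s$. Applying \eqref{eq:variation} to it gives, for $w\in\mathcal{V}$,
\[
(\psi_s)_*\,\Phi'(f^s)w^s=\int_0^s(\psi_\tau)_*\big(D\mathcal{F}(f)w\big)_\tau\,d\tau.
\]
For $Z\in\mathcal{W}$, the equation $D\mathcal{F}(f)w=Z$ is therefore solved by
\[
w^s=\Psi(f^s)\Big(\psi_s^*\int_0^s(\psi_\tau)_*Z_\tau\,d\tau\Big).
\]
The argument of $\Psi(f^s)$ lies in $\fg$, which is closed and $G$-invariant, and we have $w^0=0$. This is a smooth tame family of right inverses. Hence the image of $\mathcal{F}$ contains a neighborhood of zero in $\mathcal{W}$.

Let $\gamma_s$ be the flow of a time-dependent field in $\fg$, and put $Y_s=(T\gamma_s)^{-1}\circ\partial_s\gamma_s\in\fg$. For $0\leq j<N$, the path $s\mapsto\gamma_{j/N}^{-1}\circ\gamma_{(j+s)/N}$ starts at the identity and corresponds in the same way to the element $s\mapsto N^{-1}Y_{(j+s)/N}$ of $\mathcal{W}$. For large $N$, all these elements lie in the image of $\mathcal{F}$. By uniqueness of flows, $\gamma_{j/N}^{-1}\circ\gamma_{(j+1)/N}\in G$ for every $j$. Taking the product gives $\gamma_1\in G$. Hence $\cG\subseteq G$.
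\end{proof}

\section{Two problems on groups of diffeomorphisms}\label{sec:applications}
\subsection{Incompressible horizontal flows}
Let $\mu$ be an ordinary volume form on $M$, and let $D\subseteq TM$ be a bracket-generating subbundle. Sections of $D$ are called \emph{horizontal}. We do not assume that $D$ is equiregular.

\begin{theorem}\label{th:fluid}
Every diffeomorphism of $M$ that preserves $\mu$ and is isotopic to the identity is the time-one map of a smooth time-dependent vector field that is horizontal and divergence-free at all times.
\end{theorem}

By Moser's theorem \cite{Mos65}, the isotopy can be chosen to preserve $\mu$. If $n\leq2$, then $D=TM$ and nothing more is needed. Assume that $n\geq3$, and let $\fg$, $\cG$ and $P$ be those of case (S) for $\mu$.

We first show that the constraint is parametrized by a differential operator. The construction is dual to the extension of one-forms from $D$ to $TM$, given in \cite{Rum94} for contact structures and in \cite[Section~2.2]{CGJK19} for equiregular subbundles. As in the latter, we fix a way of writing vectors in terms of brackets.

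\begin{lemma}\label{lem:projection}
There is an operator $\Pi\colon\Gamma(TM)\to\Gamma(D)$ such that $\Pi Z=Z$ for horizontal $Z$, and $Z-\Pi Z\in\fg$ for every $Z$.
\end{lemma}

\begin{proof}
For a function $a$ and vector fields $X,Y$, Cartan's formula gives
\[
\iota_{a[X,Y]}\mu=d(a\,\iota_X\iota_Y\mu)+\dv(aY)\,\iota_X\mu-\dv(aX)\,\iota_Y\mu.
\]
Hence $a[X,Y]\equiv\dv(aY)X-\dv(aX)Y$ modulo $\fg$.

Choose horizontal fields $X_1,\dots,X_p$ that span $D$. Choose finitely many iterated brackets $X_I=[X_{i_1},[\dots,X_{i_l}]\dots]$, including the $X_i$, that span $TM$. By induction on the length of $I$, there are operators $\Pi_I\colon C^\infty(M)\to\Gamma(D)$ with $aX_I\equiv\Pi_Ia$ modulo $\fg$, where $\Pi_ia=aX_i$.

Using a complement of $D$, choose one-forms $a_I$ such that $Z=\sum_Ia_I(Z)X_I$ for all $Z$, and such that $a_I$ vanishes on $D$ when $I$ has length at least two. Then $\Pi Z=\sum_I\Pi_I(a_I(Z))$ has the required properties.
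\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fluid}]
Consider the single operator $L=\Pi P$. Its image is $\fg\cap\Gamma(D)$. Every germ of a horizontal divergence-free field is the germ of a value of $L$: write it as $P\beta$ by the Poincar\'e lemma, and extend the germ of $\beta$ to $M$.

Near any point, a nonvanishing horizontal field becomes divergence-free after multiplication by a suitable positive function. The values of $L$ therefore include a frame of $D$ near each point. By the Rashevskii--Chow theorem, the reachable group $G$ is transitive. By Theorem~\ref{th:main} it is a classical group. It preserves $\mu$, so by Remark~\ref{re:unique} it is either $\cG$ or of type (H).

To exclude (H), take a horizontal divergence-free germ $Z$ at $x$ with $w=Z|_x\neq0$. Every covector $\ell$ with $\ell(w)=0$ is the differential at $x$ of a local first integral $f$ of $Z$ with $f(x)=0$. The germ $fZ$ is horizontal and divergence-free, and its linear part is $w\otimes\ell$. This map preserves a symplectic form $\omega$ infinitesimally only if $\ell$ is a multiple of $\iota_w\omega$. But $\ell$ ranges over a space of dimension $n-1\geq2$. Hence $G=\cG$.

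Finally, let $\gamma_t$ be the flow of an arbitrary divergence-free field $Z_t$. The field $\Pi Z_t$ is horizontal and divergence-free. Let $\psi_t$ be its flow. The path $\psi_t^{-1}\circ\gamma_t$ is generated by $\psi_t^*(Z_t-\Pi Z_t)\in\fg$, so $\psi_1^{-1}\circ\gamma_1\in\cG=G$. Concatenating the two horizontal flows, with a smooth change of time, produces $\gamma_1$.
\end{proof}

\subsection{Groups containing a classical group}
In the next theorem, $H$ is an abstract subgroup of $\Diff(M)$. It need not be closed or connected. The forms $\mu$ and $\omega$ are untwisted. Part (c) is Gromov's maximality theorem \cite[Section~3.4.4]{Gro86}, which we recover along with the other two cases.

\begin{theorem}\label{th:maximal}
Assume that $H$ contains a classical group $\cG$.
\begin{enumerate}[\rm (a)]
\item In case {\rm (K)}, $H$ preserves $\xi$ or contains $\Diff_0(M)$.
\item In case {\rm (S)}, $H$ preserves $\mu$ up to sign or contains $\Diff_0(M)$.
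\item In case {\rm (H)} with $n\geq4$, $H$ preserves $\omega$ up to sign or contains the classical group of $\omega^m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the local system $\cC=\{\gamma_*P\,:\,\gamma\in H\}$, where the controls are also transported by $\gamma$. Its reachable group $G$ is generated by the groups $\gamma\cG\gamma^{-1}$. It is thus a transitive normal subgroup of $H$, and by Theorem~\ref{th:main} it is classical.

The structure of $G$ is preserved by $\fg$. By Remark~\ref{re:unique}, $G$ is $\Diff_0(M)$, or $\cG$, or in case (H) the group of $\omega^m$. If $G=\cG$, then every $\gamma\in H$ normalizes $\cG$, and so carries its structure to a $\cG$-invariant one. By the same remark, $\gamma$ preserves the structure up to a constant factor. In cases (S) and (H), this factor is $\pm1$ because the total volume is preserved.
\end{proof}

\section{Examples}\label{sec:examples}
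\subsection{One scalar control on the three-torus}
On $T^3=(\R/2\pi\mathbb{Z})^3$, with its standard volume form, consider the divergence-free fields
\[
X=\partial_z,\qquad Y=\cos z\,\partial_x+\sin z\,\partial_y.
\]
They span a contact structure $D$ and satisfy $[X,[X,Y]]=-Y$. For a function $u$, put
\[
Lu=(XYu-2YXu)\,X+(X^2u+u)\,Y.
\]
Then
\[
\dv Lu=(X^2Y-2XYX+YX^2+Y)u=0.
\]
The values of $L$ span $D$ at each point, so $G$ is transitive. Since $G$ preserves volume and the dimension is odd, we are in case (S). Hence every exact volume-preserving diffeomorphism of $T^3$ is the time-one map of $Lu_t$ for a single smooth function $u$ on $[0,1]\times T^3$.

\subsection{Stream functions with zero mean}
On $T^2$ with the form $dx\wedge dy$, let $Lu$ be the Hamiltonian field of $\partial_xu$. The admissible Hamiltonians are those with zero mean on every circle $\{y=\mathrm{const}\}$. They form a closed subspace of infinite codimension.

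The values of $L$ span the tangent bundle, so by Theorem~\ref{th:main} and Remark~\ref{re:unique} every Hamiltonian diffeomorphism is reachable. This includes the shears $(x,y)\mapsto(x+h'(y),y)$, although their generating Hamiltonians $h(y)$ are not admissible.

\subsection{A system that is not local}
On the circle, take as admissible fields the real linear combinations of $\partial_\theta$, $\cos j\theta\,\partial_\theta$ and $\sin j\theta\,\partial_\theta$, for $j=1,2$. They generate the Lie algebra of all trigonometric polynomial fields, which is dense in $\Gamma(TS^1)$. However, every time-one map of such a system is real analytic, so the reachable group is a proper subgroup of $\Diff_0(S^1)$. Thus locality cannot be dropped from Theorem~\ref{th:main}, even when the generated Lie algebra is dense.

\end{document}
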